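\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\e}{\epsilon}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\tE}{\tilde{E}}
\newcommand{\tF}{\tilde{F}}
\newcommand{\St}{\mathbf{St}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
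\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title[On blocks of De Concini-Kac forms]{On blocks of De Concini-Kac forms: even roots of unity and Langlands duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The even part algebra of Losev, Tsymbaliuk and Vu is a version of the De Concini-Kac quantum group adapted to roots of unity of either parity. We determine its blocks and the dimensions of its irreducible representations over $\BC$, for all central characters. Up to Morita equivalence, a block depends only on a pseudo-Levi subalgebra, a nilpotent element in it, and a facet of its affine root arrangement. Regular blocks are fibers of the noncommutative Springer resolution, and the dimensions in every block are computed from Lusztig's canonical bases. At even orders we obtain a Langlands duality between the quantum groups of types $B$ and $C$, and we find blocks with a nontrivial local Brauer class. In the classical types and in types $E_6,E_7$ the order of the root of unity may be smaller than the Coxeter number. In types $E_8,F_4,G_2$ finitely many further orders are left out. The main tool is a rigidity property of the noncommutative Springer resolution.
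\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{De Concini-Kac forms}\

Let $\g$ be a simple complex Lie algebra and $\e\in\BC$ a root of unity of order $\ell$. The De Concini-Kac quantum group is a finite module over its center, and its irreducible representations are distributed among the conjugacy classes of an algebraic group \cite{DK,DKP}. The basic problem is to classify these representations and to find their dimensions.

Lusztig predicted that the answer is given by canonical bases in the $K$-theory of Springer fibers \cite{Lu}. Bezrukavnikov and Mirkovi\'c constructed these bases from an algebra $\sA$, the noncommutative Springer resolution, and conjectured that $\sA$ controls the quantum group \cite[\S1.7.1]{BM}. Tanisaki \cite{Ta} proved both predictions when $\ell$ is an odd prime power, not smaller than the Coxeter number and subject to some coprimality conditions. His theorem concerns unipotent Frobenius characters and regular Harish-Chandra characters. It relies on a quantum version of derived localization, cf.~\cite{BMR,BK}. For odd $\ell$, the algebra $\sA$ was also related to the quantum category $O$ by Losev \cite{Lo} and to quantum Harish-Chandra bimodules by Vu \cite{Vu}.

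\subsection{Even orders}\

Losev, Tsymbaliuk and Vu \cite{LTV} introduced the even part algebra $U=U^{ev}_\e(\g)$. They computed its center and showed that it is Azumaya over the regular elements, for odd and even $\ell$ alike. To describe the remaining representations one has to deal with the following issues.
\begin{itemize}
\item[(I)] For even $\ell$, the Frobenius center may live on the Langlands dual group.
\item[(II)] The centralizer of a semisimple Frobenius character need not be a Levi subgroup, so parabolic induction does not reduce everything to the unipotent case. This case is left open in the introduction to \cite{Ta}, already for odd $\ell$.
\item[(III)] The stabilizer of a Harish-Chandra character need not be a parabolic subgroup. Then there is no partial flag variety on which to localize, and for small $\ell$ there are no regular blocks to translate from.
\end{itemize}

\subsection{Main results}\label{SS:main}\

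Let $\Delta,W,P,Q$ be the roots, the Weyl group, the weight lattice and the root lattice of $\g$. We normalize the invariant form by $(\alpha,\alpha)=2$ for short roots. Let $\ell_\alpha$ be the order of $\e^{(\alpha,\alpha)}$, and set
\[
\alpha^*=\ell_\alpha\alpha,\qquad d=\prod_{\alpha\in\Delta_+}\ell_\alpha .
\]
The $\alpha^*$ form a root system. Let $G$ be its simply connected group, $T^d$ the maximal torus, and $G_0$ the open Bruhat cell. Set $T=\Hom(P,\BC^\times)$. The center of $U$ is the algebra of functions on $G_0\times_{T^d/W}T/W$, formed with respect to a Frobenius map $\Fr\colon T\to T^d$.

Throughout the paper we assume the following.
\begin{itemize}
\item[(A1)] $\ell_{\alpha_i}>\max\{2,1-a_{ij}\}$ for all $i,j$, where $(a_{ij})$ is the Cartan matrix. This is the assumption of \cite[\S10]{LTV}.
\item[(A2)] If $\g$ is of type $E_8$, $F_4$ or $G_2$, then $\ell$ is sufficiently large.
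\end{itemize}

Take $g\in G_0$. It is conjugate to $s\exp(e)$, where $s\in T^d$ and $e$ is a nilpotent element of the Lie algebra $\h$ of $H=Z_G(s)$. The roots of $H$ are the $\alpha^*$ with $\alpha$ in $\Phi=\{\alpha\in\Delta\,|\,\alpha^*(s)=1\}$. Let $W_H$ be the Weyl group of $H$ and $\Lambda\subset\BR\Phi$ the weight lattice of its root system. The fiber $U_g$ of $U$ at $g$ is the product of algebras $U_{g,t}$, where $t$ runs over $\Fr^{-1}(s)$ modulo $W_H$. We call them \emph{blocks}.

A \emph{logarithm} of $t\in\Fr^{-1}(s)$ is an element $x\in P\otimes\BR$ such that
\[
\langle x,\alpha^\vee\rangle\in\BZ\quad\text{and}\quad t(\alpha)=\e^{2(x,\alpha)}\qquad\text{for all }\alpha\in\Phi.
\]
We write $\bar x$ for its projection to $\BR\Phi$. The hyperplanes $\langle x,\alpha^\vee\rangle\in\ell_\alpha\BZ$, $\alpha\in\Phi$, form the affine root arrangement of $H$. Fix an alcove $C$ with $0\in\overline{C}$. After replacing $t$ by a $W_H$-conjugate, we can find a logarithm in $\overline{C}$.

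Let $\sA$ be the noncommutative Springer resolution for $\h$, and $\sA_e$ its fiber at $e$. The simple $\sA_e$-modules correspond to the simple exotic sheaves $\CL$ supported on the Springer fiber of $e$ in $H$. The classes of these sheaves form Lusztig's canonical basis \cite[\S5]{BM}. Let $D_\CL$ be the polynomial on $\BR\Phi$ with $D_\CL(\lambda)=\chi(\CL\otimes\CO(-\lambda))$ for $\lambda\in\Lambda$. Our conventions are fixed in Section \ref{S:NCS}.

\begin{Thm}\label{Thm:dim}
Let $x\in\overline{C}$ be a logarithm of $t$. The irreducible $U_{g,t}$-modules are indexed by the simple exotic sheaves $\CL$ on the Springer fiber of $e$ such that $D_\CL(\bar x)\neq0$. The module indexed by $\CL$ has dimension
\[
d\cdot D_\CL(\bar x).
\]
\end{Thm}

\begin{Thm}\label{Thm:blocks}
(a) If $x\in C$, then $U_{g,t}$ is Morita equivalent to $\sA_e$.

\noindent
(b) In general, the Morita class of $U_{g,t}$ depends only on $[\h,\h]$, on $e$, and on the facet containing $\bar x$. It does not otherwise depend on $\g$, $\e$, $s$ or $t$.
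\end{Thm}

Suppose $\g$ is not simply laced, and let $m\in\{2,3\}$ be the ratio of the squared root lengths. If $m$ divides the order of $\e^2$, then the Lie algebra of $G$ is the Langlands dual $\g^\vee$. Otherwise it is $\g$. So Theorems \ref{Thm:dim} and \ref{Thm:blocks} have the following consequence.

\begin{Cor}[Langlands duality]\label{Cor:dual}
Let the order of $\e^2$ be divisible by $m$, and let the order of $\e'^2$ be prime to $m$. The algebras $U^{ev}_\e(\g)$ and $U^{ev}_{\e'}(\g^\vee)$ have the same group $G$. Two of their blocks over the same $g\in G_0$ are Morita equivalent whenever their logarithms lie in the same facet. The dimensions of the irreducible modules in both blocks are given by the same polynomials $D_\CL$.
\end{Cor}

Not every block at an even order has a counterpart at an odd order. The next result explains why (III) is a real obstruction.

\begin{Thm}\label{Thm:Brauer}
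The completion of $U$ at $(s,Wt)$ is a matrix algebra over the fraction field of its center if and only if the stabilizer of $t$ in $W$ is a parabolic subgroup of $W_H$.
\end{Thm}

In types $B$, $C$, $D$ a non-parabolic stabilizer can occur only when $\e^2$ has even order. It does occur, for example in type $D_4$ with $s$ central, see Remark \ref{Rem:nonsplit}.

Let us say what is not proved here. We work over $\BC$ only. Assumption (A2) excludes finitely many orders in three types, and we do not make the bound explicit. We do not treat the torus-graded refinement considered in \cite{Ta}.

\subsection{Outline}\

We do not use a localization theorem. Instead, we split $U$ over the regular locus near $s$ and identify the splitting module with a known one. Describing $\sA$ through the regular locus is an idea of \cite{Do,BR2}, used for quantum groups in \cite{Lo,Vu}. Reduction to codimension one goes back to \cite{AJS}. The maximality argument in Proposition \ref{Prop:rigid} is standard for noncommutative crepant resolutions, cf.~\cite{IW}.

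Section \ref{S:setting} collects facts about $U$. In Section \ref{S:NCS} we prove a descent lemma and the rigidity of $\sA$. In Section \ref{S:split} we construct the splitting modules, and in Section \ref{S:transl} we compute translation functors in terms of them. In Section \ref{S:ident} we identify the splitting modules. The main results are deduced in Section \ref{S:proofs}.

\section{Setting}\label{S:setting}

\subsection{The even part algebra}\label{SS:facts}\

The algebra $U$ is a $Q$-graded Hopf algebra with generators $\tE_i,\tF_i$ and $K^{2\lambda}$, $\lambda\in P$. We regard $K^{2\lambda}$ as the character $\lambda$ of $T$. Let $P^*\subset P$ and $Q^*\subset Q$ be the weight and root lattices of $G$.

Fix a root $\e^{1/\mathsf{N}}$ as in \cite{LTV}. For $\mu\in P$, let $\e^{2\mu}\in T$ be the point $\lambda\mapsto\e^{2(\lambda,\mu)}$. The homomorphism $\mu\mapsto\e^{2\mu}$ is $W$-equivariant. Its kernel is contained in $P^*$ and meets $Q$ in $Q^*$.

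For $t\in T$, let $\mathsf{Z}(t)$ be the baby Verma module with highest weight $t\e^{-2\rho}$. It has dimension $d$. Its Frobenius character is the point $\Fr(t)\in T^d$ given by $\lambda\mapsto t(\lambda)^{-1}\e^{2(\lambda,\rho)}$, $\lambda\in P^*$. The map $\Fr$ is $W$-equivariant, its fibers are the cosets of $\e^{2Q}$, and $\alpha^*(\Fr t)=t(\alpha)^{-\ell_\alpha}$. We have $\Fr(t\e^{2\mu})=z_\mu\Fr(t)$ for a central element $z_\mu\in G$.

We use the following results of \cite[\S\S6, 9, 10]{LTV}.
\begin{itemize}
\item[(F1)] The algebra $U$ is free over its Frobenius center $Z_{Fr}\simeq\BC[G_0]$, and the grading of $Z_{Fr}$ comes from conjugation by $T^d$. The algebra $Z_{Fr}$ is generated by the $\tE_\beta^{\ell_\beta},\tF_\beta^{\ell_\beta}$, $\beta\in\Delta_+$, and the $K^{2\lambda}$, $\lambda\in P^*$. Simple roots $\beta$ suffice to generate it as a Poisson algebra.
\item[(F2)] The center is $Z=Z_{Fr}\otimes_{\BC[T^d]^W}Z_{HC}$, where $Z_{HC}\simeq\BC[T]^W$ acts on $\mathsf{Z}(t)$ by evaluation at $t$.
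\item[(F3)] Over the regular elements of $G_0$, the algebra $U$ is Azumaya of rank $d^2$ over $Z$.
\item[(F4)] The algebra $U$ degenerates to a twisted Laurent polynomial algebra. Hence it has finite global dimension.
\item[(F5)] If $g,g'\in G_0$ are conjugate, then $U_g\simeq U_{g'}$.
\end{itemize}
The isomorphisms in (F5) come from integrating the Hamiltonian derivations of $U$, see \cite{BG}. These derivations kill $Z_{HC}$, since its elements lift to central elements before $\e$ is specialized. So the isomorphisms are $Z_{HC}$-linear.

\subsection{Tensor products}\

Finite dimensional rational modules over the Lusztig form are graded $U$-modules. We call them \emph{rational}. Let $\theta_\mu$, $\mu\in P$, be the automorphism of $Z_{Fr}$ that fixes all $\tE_\beta^{\ell_\beta},\tF_\beta^{\ell_\beta}$ and multiplies $K^{2\lambda}$ by $\e^{2(\lambda,\mu)}$. Let $\fu=U_1$ be the fiber at the counit.

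\begin{Lem}\label{Lem:Hopf}
(a) $Z_{Fr}$ is a Hopf subalgebra of $U$.

\noindent
(b) Let $V$ be a rational module with weights in $\mu+Q$, and $N$ any $U$-module. Then $z\in Z_{Fr}$ acts on $V\otimes N$ as $1\otimes\theta_\mu(z)$.

\noindent
(c) On $G_0$, the automorphism $\theta_\mu$ is multiplication by $z_\mu$ composed with conjugation by an element of $T^d$.

\noindent
(d) There is an isomorphism of $U$-modules $U\otimes_{Z_{Fr}}N\simeq\fu\otimes N$, natural in $N$.
\end{Lem}

\begin{proof}
(a) In the notation of \cite{LTV}, the coproduct of $\tE_i$ is $1\otimes\tE_i+\tE_i\otimes K^{-\gamma(\alpha_i)}$, and $\gamma(Q^*)=2P^*$. By the $q$-binomial theorem, the coproduct of $\tE_i^{\ell_{\alpha_i}}$ lies in $Z_{Fr}\otimes Z_{Fr}$. The same holds for $\tF_i^{\ell_{\alpha_i}}$ and for $K^{2\lambda}$, $\lambda\in P^*$. The coproduct is defined before specialization, so it respects Poisson brackets. Now apply (F1). The antipode is handled in the same way.

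(b) The $\tE_\beta^{\ell_\beta},\tF_\beta^{\ell_\beta}$ vanish in the Lusztig form. So the elements of $Z_{Fr}$ of nonzero degree kill $V$. The coproduct of $z=\tE_\beta^{\ell_\beta}$ or $\tF_\beta^{\ell_\beta}$ is $1\otimes z$ plus terms whose first factor has nonzero degree. By (a), these terms act by zero. The claim for $K^{2\lambda}$ is clear.

(c) By \cite[\S6]{LTV}, the coordinates on the two unipotent factors of $G_0$ are $\tE_\beta^{\ell_\beta}K^{\gamma(\beta^*)}$ and $\tF_\beta^{\ell_\beta}K^{\kappa(\beta^*)}$, where $\gamma+\kappa=2$. Since $\theta_\mu$ fixes $K^{2\beta^*}$, it rescales these coordinates by the values of a single character of $Q^*$ on their degrees. On $T^d$ it is the translation by $z_\mu$.

(d) By (a), the maps $a\otimes n\mapsto\bar a_{(1)}\otimes a_{(2)}n$ and $\bar a\otimes n\mapsto a_{(1)}\otimes S(a_{(2)})n$ are well defined. They are mutually inverse.
\end{proof}

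\begin{Lem}\label{Lem:minuscule}
Suppose $\g$ is not of type $E_8,F_4,G_2$. Then $\fu$ is a direct summand of a direct sum of tensor products of minuscule modules.
\end{Lem}

\begin{proof}
The minuscule representations of the simply connected group with Lie algebra $\g$ are jointly faithful. So every Weyl character occurs in a product of minuscule characters, and every simple rational module is a subquotient of a tensor product of minuscule modules. The same holds for every simple $\fu$-module $L$, since its highest weight is $\e^{2\lambda}$ for some dominant $\lambda\in Q$.

Let $\St$ be the Steinberg module. It is a simple $U$-module of dimension $d$ \cite[\S7]{LTV}. Its Harish-Chandra character is a $W$-fixed point of $T$, so $Z$ is \'etale over $Z_{Fr}$ at its central character. By (F1) and (F3), its block has dimension $d^2$, and so is $\End(\St)$. Thus $\St$ is projective and injective over its fiber algebra. In particular, it is a direct summand of a tensor product of minuscule modules.

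Let $Y$ be a subquotient of such a tensor product $Y'$. By adjunction, $\St\otimes Y$ is projective over its fiber algebra, and the same holds for all other subquotients of $Y'$. So $\St\otimes Y$ is a direct summand of $\St\otimes Y'$. Take $Y=\St^*\otimes L$. Then $\St\otimes Y$ is a projective $\fu$-module mapping onto $L$, and the lemma follows.
\end{proof}

\subsection{Logarithms}\label{SS:log}\

Fix $s\in T^d$ and $t_0\in\Fr^{-1}(s)$, and keep the notation of Section \ref{SS:main}. For $\alpha\in\Phi$, the number $t_0(\alpha)$ is a power of $\e^{(\alpha,\alpha)}$. Prescribing the integers $\langle x_0,\alpha^\vee\rangle$ on a base of $\Phi$, we get a logarithm $x_0$ of $t_0$. Set
\[
\Sigma=x_0+P,\qquad t_x=t_0\,\e^{2(x-x_0)}\quad(x\in\Sigma).
\]
Then $x$ is a logarithm of $t_x$, and $\Fr(t_x)=z_{x-x_0}s$.

The affine Weyl group $W^a=W_H\ltimes\sum_{\alpha\in\Phi}\BZ\alpha^*$ preserves $\Sigma$. Write $\bar w$ for the linear part of $w\in W^a$. A check on reflections and translations gives
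\begin{equation}\label{eq:equiv}
t_{wx}=\bar w\,t_x .
\end{equation}
Let $W_x\subset W^a$ be the stabilizer of $x$. By Steinberg's theorem, the stabilizer of $t_x$ in $W$ is generated by the reflections $s_\alpha$ with $t_x(\alpha)=1$. So it is $\overline{W}_x$, the isomorphic image of $W_x$ in $W_H$.

\section{Noncommutative Springer resolution}\label{S:NCS}

\subsection{Bundles on the regular locus}\

Let $\ft$ be the Lie algebra of $T^d$, and $\m$ the $H$-stable complement of $\h$ in the Lie algebra of $G$. Let $R_0$ be the completion of $\BC[G]$ at $s$. The map $(a,b)\mapsto\exp(b)\,s\exp(a)\exp(-b)$ identifies $R_0$ with the completion of $\BC[\h\oplus\m]$ at $0$. Let $S$ be the completion of $\BC[\ft]$ at $0$, and set
\[
R=R_0\otimes_{S^{W_H}}S,\qquad X=\Spec R .
\]
We write $\n$ for the maximal ideal of $R$. For $\alpha\in\Phi$, we also denote by $\alpha$ the linear function $\alpha^*\in S$. Let $X^{\reg}\subset X$ be the preimage of the regular elements of $\h$. These correspond to the regular elements of $G$ near $s$.

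The following facts are standard consequences of Kostant's theorems on $\h\to\ft/W_H$. For a reflection subgroup $W'\subset W_H$, the ring $R^{W'}=R_0\otimes_{S^{W_H}}S^{W'}$ is a normal complete intersection, free over $R_0$, and $R$ is free over it. The rings $R/\alpha R$ are normal domains. The scheme $X^{\reg}$ is regular. Its complement has codimension at least $2$ in $X$ and in each divisor $\alpha=0$.

Let $\CB$ be the flag variety of $H$ and $\tilde\h\to\h$ the Grothendieck-Springer map. Then $Y=\tilde\h\times_\h\Spec R_0$ is a resolution of $X$ with closed fiber $\CB$. It contains $X^{\reg}$ with complement of codimension at least $2$.

By a \emph{bundle} we mean a vector bundle on $X^{\reg}$, identified with its reflexive $R$-module of sections. Tensor products of bundles are taken on $X^{\reg}$. We write $\add M$ for the class of direct summands of finite sums of copies of $M$. For $\lambda\in\Lambda$, let $\CO(\lambda)$ be the line bundle on $\tilde\h$ whose fiber over the base point of $\CB$ has weight $\lambda$. Let $L_\lambda$ be its restriction to $X^{\reg}$. This does not depend on the choice of a Borel subgroup containing $T^d$, and $w_*L_\lambda\simeq L_{w\lambda}$ for $w\in W_H$.

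\begin{Lem}\label{Lem:PicBr}
The map $\lambda\mapsto L_\lambda$ is an isomorphism $\Lambda\to\Pic(X^{\reg})$. Every Azumaya algebra on $X^{\reg}$ is the endomorphism algebra of a bundle.
\end{Lem}

\begin{proof}
By purity, $X^{\reg}$ and $Y$ have the same Picard group and the same Brauer group, see \cite{Ce} for the latter. Since $H^1(\tilde\h,\CO)=0$, a line bundle on $Y$ is determined by its restriction to $\CB$. So $\Pic(Y)=\Pic(\CB)=\Lambda$. By proper base change, $H^2(Y,\mu_n)=H^2(\CB,\mu_n)=\Lambda/n\Lambda$. The Kummer sequence now shows that the Brauer group of $Y$ is trivial.
\end{proof}

If $M\neq0$ is a bundle and $\det M\simeq L_\lambda$, we define its \emph{slope} by
\[
\sigma(M)=\lambda/\operatorname{rk}M\in\Lambda\otimes\BQ .
\]
Two bundles splitting the same Azumaya algebra differ by some $L_\lambda$. So a splitting bundle is determined by its slope.

The Lie algebra $\ft$ acts on $R$ by conjugation. A \emph{grading} of a finitely generated $R$-module $M$ is a compatible action of $\ft$ that is diagonalizable on each $M/\n^kM$. For $w\in W_H$, let $p_w\colon R\to S$ be dual to the map $\xi\mapsto(w\xi,\xi)$ from $\ft$ to $\h\times_{\ft/W_H}\ft$. Let $\mathbb{K}$ be the fraction field of $S$. For a graded bundle $M$, let $\ch_w(M)$ be the character of $\ft$ on $M\otimes_{R,p_w}\mathbb{K}$. We have $\ch_w(L_\lambda)=e^{w\lambda}$. A graded line bundle is some $L_\lambda$ with shifted grading, because a free graded module of rank one has a homogeneous generator. Applying this to $\det M$, we get
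\begin{equation}\label{eq:slope}
\text{the average weight of }\ch_w(M)\text{ is }w\sigma(M)+c,\text{ with }c\text{ independent of }w.
\end{equation}

\subsection{Descent}\

\begin{Lem}\label{Lem:descent}
Let $W'\subset W_H$ be a reflection subgroup. Let $\Gamma$ be an $R^{W'}$-algebra acting on a bundle $M$, such that $R\otimes_{R^{W'}}\Gamma\to\mathcal{E}nd(M)$ is an isomorphism on $X^{\reg}$. If $\sigma(M)$ is $W'$-invariant, then $M\simeq R\otimes_{R^{W'}}M'$ for a $\Gamma$-module $M'$.
\end{Lem}

\begin{proof}
For $w\in W'$, the bundle $w_*M$ splits the same algebra as $M$ and has the same slope. So there is a $w$-semilinear automorphism $\phi_w$ of $M$ commuting with $\Gamma$. It is unique up to $R^\times$.

Let $r=s_\alpha$ be a Coxeter generator of $W'$. The module $M/\alpha M$ is torsion free over $R/\alpha R$, and $\phi_r$ acts on it linearly, commuting with $\Gamma$. So it acts by a unit of the normal ring $R/\alpha R$. After rescaling, we may assume that $\phi_r$ is the identity on $M/\alpha M$, hence on $M/\n M$. Then the $\phi_r$ satisfy the Coxeter relations up to factors in $1+\n$. Together with $1+\n$ they generate an extension of $W'$ by $1+\n$. This extension splits, since $1+\n$ is uniquely divisible.

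We obtain a semilinear action of $W'$ on $M$ commuting with $\Gamma$. Each generator $s_\alpha$ acts on $M/\alpha M$ by an element of $1+\n$ with square $1$, that is, trivially. By conjugation this holds for all reflections in $W'$. Put $M'=M^{W'}$. The inertia group of a prime of height one in $R$ is trivial or generated by a reflection. So $R\otimes_{R^{W'}}M'\to M$ is an isomorphism in codimension one. Both sides are reflexive, so it is an isomorphism.
\end{proof}

\subsection{Rigidity}\

Let $r$ be a wall of $C$, parallel to the kernel of $\alpha^\vee$. Choose $\nu\in\Lambda$ on this hyperplane. The \emph{reflection functor} on bundles is
\begin{equation}\label{eq:refl}
\Theta_r\CF=L_\nu\otimes\bigl(R\otimes_{R^{s_\alpha}}(L_{-\nu}\otimes\CF)\bigr).
\end{equation}
By Lemma \ref{Lem:descent}, it does not depend on $\nu$. The group $W_H\ltimes\Lambda$ acts on isomorphism classes of bundles: the element $\omega\colon x\mapsto\bar\omega x+\beta$ acts by $\omega\CF=L_\beta\otimes\bar\omega_*\CF$. If $\omega C=C$, then $\omega\Theta_r\CF\simeq\Theta_{\omega r}\,\omega\CF$.

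In \cite[\S2.3]{BM}, the reflection functor for a finite simple root is pushforward to the partial Grothendieck-Springer variety followed by pullback. The functors for the affine simple roots are conjugates of these under the affine braid group action of \cite{BR1}. On $X^{\reg}$ that action reduces to the action of $W_H\ltimes\Lambda$ above. So the functors of \cite{BM} restrict to the functors \eqref{eq:refl}. Here we choose the Borel subgroup of $H$ so that $C$ is the fundamental alcove in the conventions of \cite{BM}.

\begin{Thm}[{\cite[Theorem 1.5.1, \S\S2.3--2.5]{BM}}]\label{Thm:BM}
There is a vector bundle $\CE$ on $\tilde\h$ with the following properties.

\noindent
(a) It is a tilting generator, and the t-structure it defines is the exotic one.

\noindent
(b) It is a finite direct sum of bundles obtained from $\CO$ by applying reflection functors. In particular, it is equivariant for dilations and for a finite cover of $H$.

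\noindent
(c) The reflection functors take $\CE$ to projective objects of the exotic heart.
\end{Thm}

We set $\sA=\End(\CE)$. This algebra has finite global dimension because $\tilde\h$ is smooth. It is projective over $\BC[\h]$ by Grothendieck duality, since the canonical bundle of $\tilde\h$ is trivial. Let $E$ be the restriction of $\CE$ to $X^{\reg}$. Then $\End(E)=\sA\otimes_{\BC[\h]}R_0$, and $\add E$ is stable under all $\Theta_r$.

We will use two classical results.
\begin{itemize}
\item[(AG)] A reflexive $R_0$-module whose endomorphism algebra is free over $R_0$ is free \cite[Theorem 4.4]{AG}.
\item[(S)] Let $W'\subset W_H$ be a reflection subgroup and $r_1\cdots r_k$ a reduced expression of its longest element. Then the bimodule $R\otimes_{R^{W'}}R$ is a direct summand of $R\otimes_{R^{r_1}}\dots\otimes_{R^{r_k}}R$. This follows by base change from the same statement for $S$ \cite{So}.
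\end{itemize}

\begin{Lem}\label{Lem:CM}
Let $\Gamma$ be an $R^{W'}$-algebra that is free of finite rank over $R_0$, is Azumaya over the regular locus, and has finite global dimension. Then every finitely generated $\Gamma$-module $N$ that is free over $R_0$ is projective.
\end{Lem}

\begin{proof}
The reduced trace identifies $\Gamma$ with $\Hom_{R^{W'}}(\Gamma,R^{W'})$, as both are reflexive. Since $R^{W'}$ is Gorenstein, we get $\Gamma\simeq\Hom_{R_0}(\Gamma,R_0)$. Hence $\Ext^i_\Gamma(N,\Gamma)=\Ext^i_{R_0}(N,R_0)=0$ for $i>0$. A module of finite projective dimension with this property is projective.
\end{proof}

\begin{Prop}\label{Prop:rigid}
Let $M\neq0$ be a bundle such that $\End(M)$ is free over $R_0$ and $\Theta_rM\in\add M$ for all walls $r$ of $C$. Then $\add M=\add E$.
\end{Prop}

\begin{proof}
Apply (S) to the walls through $0$. We get $R\otimes_{R_0}M\in\add M$. So the algebra $R\otimes_{R_0}\End_{R_0}(M)$ is free over $R_0$, and hence so is $\End_{R_0}(M)$. By (AG), the module $M$ is free over $R_0$. Therefore $R\in\add M$, and Theorem \ref{Thm:BM}(b) gives $E\in\add M$.

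It follows that $\Hom(E,M)$ is free over $R_0$. By Lemma \ref{Lem:CM}, it is projective over $\End(E)$. The functor $\Hom(E,-)$ is fully faithful on bundles, so $M\in\add E$.
\end{proof}

\begin{Cor}\label{Cor:Omega}
If $\omega\in W_H\ltimes\Lambda$ preserves $C$, then it preserves $\add E$.
\end{Cor}

\begin{proof}
Apply Proposition \ref{Prop:rigid} to $\omega E$.
\end{proof}

\section{Splitting modules}\label{S:split}

\subsection{Completions}\

Using $\Fr$ and $\exp$, we identify the formal neighborhood of $1$ in $T$ with that of $0$ in $\ft$. Let $\tau\in T(S)$ be the tautological point. For $x\in\Sigma$, let $\varphi_x\colon Z_{Fr}\to R_0$ be the composition of $\theta_{x-x_0}$ with the natural map, and put
\[
\eta_x\colon Z_{HC}\to S,\qquad f\mapsto f(t_x\tau).
\]
By (F2) and Lemma \ref{Lem:Hopf}(c), these two maps identify $R_x:=R^{\overline{W}_x}$ with the completion of $Z$ at $(\Fr(t_x),Wt_x)$. Set
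\[
U_x=U\otimes_ZR_x,\qquad\tU_x=U\otimes_ZR .
\]
The algebra $U_x$ is a direct factor of $U\otimes_{Z_{Fr},\varphi_x}R_0$. So both algebras are free over $R_0$. By (F3) and (F4), the algebra $U_x$ satisfies the assumptions of Lemma \ref{Lem:CM}, and $\tU_x$ is Azumaya on $X^{\reg}$. For $w\in W_H$ we have an isomorphism of graded algebras
\begin{equation}\label{eq:fiber}
\tU_x\otimes_{R,p_w}\mathbb{K}\simeq\End_{\mathbb{K}}\bigl(\mathsf{Z}(w(t_x\tau))\bigr).
\end{equation}
Up to a shift, the character of a baby Verma module is
\[
\chi_{\St}=\prod_{\alpha\in\Delta_+}\frac{e^{\alpha^*/2}-e^{-\alpha^*/2}}{e^{\alpha/2}-e^{-\alpha/2}} .
\]
It is $W$-invariant and has dimension $d$.

\begin{Prop}\label{Prop:split}
There is a unique bundle $M_x$ with $\tU_x=\End(M_x)$ and $\sigma(M_x)=\bar x$. It has a grading, compatible with that of $\tU_x$, such that
\begin{equation}\label{eq:char}
\ch_w(M_x)=e^{wx}\chi_{\St}\qquad\text{for all }w\in W_H.
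\end{equation}
\end{Prop}

\begin{proof}
\emph{Step 1.} By Lemma \ref{Lem:PicBr}, there is a bundle $M$ with $\tU_x=\End(M)$. Fix a grading of the line bundle $\det M$. The derivation of $\tU_x$ given by $\xi\in\ft$ lifts to $M$ locally on $X^{\reg}$, uniquely up to adding a function. Exactly one lift induces the given operator on $\det M$. By this uniqueness, the local lifts glue, and the lifts of different $\xi$ commute. Their semisimple parts define a grading of $M$ compatible with that of $\tU_x$. Since $M$ is an indecomposable $\tU_x$-module, its weights lie in one coset of $Q$.

\emph{Step 2.} Write $\sigma=\sigma(M)$. By \eqref{eq:slope} and \eqref{eq:fiber}, we can shift the grading so that $\ch_w(M)=e^{w\sigma}\chi_{\St}$ for all $w$. Let $a$ be the degree of the highest weight vector at $p_1$. The highest weight vector at $p_w$ has degree $a+w\sigma-\sigma$. In particular, $w\sigma-\sigma\in Q$.

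For $\lambda\in P$, consider the operator that acts on the degree $b$ part of $M$ by $\e^{-2(\lambda,b-a)}K^{2\lambda}$. It commutes with $\tU_x$, so it is an element of $R$. We compute its value at the closed point using the highest weight vector at $p_w$. The result is the value on $\lambda$ of
\[
(wt_x)\,\e^{-2\rho}\,\e^{-2(w\sigma-\sigma)}\in T.
\]
So this point does not depend on $w$. By \eqref{eq:equiv}, we have $wt_x=t_x\e^{2(wx-x)}$. Hence $(w-1)(\bar x-\sigma)\in Q^*$ for all $w\in W_H$.

\emph{Step 3.} Take $w=s_\alpha$. Since $\alpha^*$ is a primitive vector of $Q^*$, we get $\langle\bar x-\sigma,(\alpha^*)^\vee\rangle\in\BZ$ for all $\alpha\in\Phi$. Thus $\bar x-\sigma\in\Lambda$. Put $M_x=M\otimes L_{\bar x-\sigma}$ and shift the grading by $x-\bar x$. Uniqueness holds because a splitting bundle is determined by its slope.
\end{proof}

\subsection{The functors $\sF_x$ and $\Theta_x$}\

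Let $x\in\Sigma\cap\overline{C}$. A finitely generated $U_x$-module is a \emph{lattice} if it is reflexive over $R_0$ and locally free on the regular locus. For a lattice $N$, define the bundle
\[
\sF_x(N)=\Hom_{\tU_x}(R\otimes_{R_x}N,M_x),\qquad\text{so that}\qquad R\otimes_{R_x}N\simeq\Hom_R(\sF_x(N),M_x).
\]
We have $\sF_x(U_x)=M_x$ and $\End(\sF_x(N))^{\mathrm{op}}=R\otimes_{R_x}\End_{U_x}(N)$. For a bundle $\CF$, we view $\Hom_R(\CF,M_x)$ as a $U_x$-lattice and set
\[
\Theta_x\CF=\sF_x\bigl(\Hom_R(\CF,M_x)\bigr).
\]

\begin{Lem}\label{Lem:Theta}
(a) $\Theta_x\CF$ is a direct summand of $\Theta_{r_1}\cdots\Theta_{r_k}\CF$ for some walls $r_i$ containing $x$. In particular, $\Theta_x$ preserves $\add E$.

\noindent
(b) If $x\in C$, then $\Theta_x\CF\simeq\CF$. If $x$ lies on exactly one wall $r$, then $\Theta_x\CF\simeq\Theta_r\CF$.

\noindent
(c) $\Theta_xM_x\simeq M_x^{\oplus|W_x|}$.
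\end{Lem}

\begin{proof}
Let $r$ be a wall containing $x$, with $\alpha$ and $\nu$ as in \eqref{eq:refl}, and write $R'=R^{s_\alpha}$. The slope $\bar x-\nu$ of $L_{-\nu}\otimes M_x$ is $s_\alpha$-invariant. By Lemma \ref{Lem:descent}, we have $L_{-\nu}\otimes M_x\simeq R\otimes_{R'}M'$ for a module $M'$ over $R'\otimes_{R_x}U_x$. Since $R\simeq\Hom_{R'}(R,R')$, we get $\Hom_R(\CF,M_x)\simeq\Hom_{R'}(L_{-\nu}\otimes\CF,M')$. Hence there is an isomorphism of $\tU_x$-modules
\[
R\otimes_{R'}\Hom_R(\CF,M_x)\simeq\Hom_R(\Theta_r\CF,M_x).
\]
By definition, $R\otimes_{R_x}\Hom_R(\CF,M_x)\simeq\Hom_R(\Theta_x\CF,M_x)$. This gives (b). The reflections in the walls through $x$ are Coxeter generators of $W_x$, so (a) follows from (S). Part (c) holds because $\Hom_R(M_x,M_x)=\tU_x$ is free of rank $|W_x|$ over $U_x$.
\end{proof}

\section{Translation bimodules}\label{S:transl}

\begin{defi}
A rational module $V$ is \emph{small} if the following holds. Whenever $\nu,\nu'$ are weights of $V$, $\alpha\in\Delta$, and $k$ is an integer with $|k|\leqslant\ell_\alpha/2$ and $\nu-\nu'-k\alpha\in Q^*$, we have $\nu-\nu'=k\alpha$.
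\end{defi}

So the weights of a small module are distinct modulo $Q^*$, and $\nu-\nu'\in\BZ\alpha+Q^*$ implies $\nu-\nu'\in\BZ\alpha$.

\begin{Lem}\label{Lem:small}
Minuscule modules are small. The Weyl module with a given highest weight is small for all sufficiently large $\ell$.
\end{Lem}

\begin{proof}
Put $\beta=\nu-\nu'-k\alpha\in Q^*$. For every $\delta\in\Delta$ we have
\[
|\langle\beta,(\delta^*)^\vee\rangle|\leqslant\frac{|\langle\nu-\nu',\delta^\vee\rangle|}{\ell_\delta}+\frac12|\langle\alpha^*,(\delta^*)^\vee\rangle| .
\]
If $V$ is minuscule, then $\g$ is not of type $G_2$, and the right-hand side is at most $\frac23+1$ by (A1). In general the second term is at most $\frac32$, and the first tends to $0$ as $\ell$ grows. In both cases the pairings of $\beta$ with all coroots lie in $\{0,\pm1\}$. An element of the root lattice with this property is zero.
\end{proof}

For $x,y\in\Sigma\cap\overline{C}$, let $R_{xy}\subset R$ be the ring of invariants of the linear parts of $W_x\cap W_y$. It contains $R_x$ and $R_y$.

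\begin{Prop}\label{Prop:transl}
Let $x,y\in\Sigma\cap\overline{C}$ and $\mu=y-x$. Suppose the Weyl module $V$ with extremal weight $\mu$ is small. Then the $U$-$U_x$-bimodule $V\otimes U_x$ has a direct summand $B_{yx}$ with the following properties.

\noindent
(a) It is a $U_y$-$U_x$-bimodule, projective on each side.

\noindent
(b) The actions of $R_x$ and $R_y$ extend to an action of $R_{xy}$ by bimodule endomorphisms, and
\[
R\otimes_{R_{xy}}B_{yx}\simeq\Hom_R(M_x,M_y)
\]
as $\tU_y$-$\tU_x$-bimodules.

\noindent
(c) If $V$ is minuscule, then $V\otimes U_x=\bigoplus_{y'}B_{y'x}$, where $y'$ runs over the points of $\overline{C}$ such that $y'-x$ is a weight of $V$.
\end{Prop}

\begin{proof}
Put $B=V\otimes U_x$ and $\widetilde{B}=R\otimes_{R_x}B$. These are free over $R_0$. By Lemma \ref{Lem:Hopf}(b), the left action of $Z_{Fr}$ is given by $\varphi_y$. So $\widetilde{B}$ is a module over $Z_{HC}\otimes_{\BC[T^d]^W}R$.

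\emph{Step 1: the generic decomposition.} Let $R'$ be obtained from $R$ by inverting all $\alpha\in\Phi$. Over $R'$ the Frobenius character is regular semisimple. So the maps $\eta_{x+\nu}$, $\nu\in(\mu+Q)/Q^*$, identify $Z_{HC}\otimes_{\BC[T^d]^W}R'$ with a product of copies of $R'$. Accordingly,
\[
R'\otimes_R\widetilde{B}=\bigoplus_\nu\widetilde{B}_\nu .
\]
The ranks of the summands can be computed at $p_1$. The module $V\otimes\mathsf{Z}(t)$ is filtered by the $\mathsf{Z}(t\e^{2\nu})$ with multiplicities $\dim V_\nu$. By \eqref{eq:fiber}, only weights $\nu$ of $V$ occur, and $\widetilde{B}_\nu$ has rank $d^2\dim V_\nu$. Let $\pr_\nu$ be the projection to $\widetilde{B}_\nu$. The group $\overline{W}_x$ acts on $\widetilde{B}$, and $w\widetilde{B}_\nu=\widetilde{B}_{w\nu}$ because $w\circ\eta_{x+\nu}=\eta_{x+w\nu}$.

\emph{Step 2: congruences.} Let $\alpha\in\Phi$ and $\nu\in\overline{W}_x\mu$. Suppose $\nu'\neq\nu$ is a weight of $V$ with $\eta_{x+\nu'}\equiv\eta_{x+\nu}$ modulo $\alpha$. We claim that $s_\alpha\in\overline{W}_x$ and $\nu'=s_\alpha\nu$. The argument is a variant of \cite[II.7.7]{Ja}.

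Modulo $\alpha$ we have $t_{x+\nu'}\tau=w(t_{x+\nu}\tau)$ for some $w\in W$. This $w$ fixes the hyperplane $\alpha=0$ pointwise, so $w\in\{1,s_\alpha\}$. Smallness rules out $w=1$. By \eqref{eq:equiv}, we get $x+\nu'-s_\alpha(x+\nu)\in Q^*$. Smallness now gives $\nu'-\nu\in\BZ\alpha$, and so this difference lies in $\BZ\alpha^*$. Thus $x+\nu'$ is the reflection of $x+\nu$ in a hyperplane of the affine root arrangement. Since $|\nu'|\leqslant|\nu|$, the point $x$ is not strictly on the side of $x+\nu$. It is not strictly on the other side either, because $x$ and $x+\nu$ lie in one closed alcove. So $x$ lies on the hyperplane, which proves the claim.

In this situation $s_\alpha$ does not fix $t_{x+\nu}$, since it fixes $t_x$ and $s_\alpha\nu-\nu\notin Q^*$. So $T\to T/W$ is \'etale at $t_{x+\nu}\tau$ modulo $\alpha$. Hence there is $f\in Z_{HC}$ such that
\[
\eta_{x+\nu}(f)-\eta_{x+\nu'}(f)=(1-s_\alpha)\eta_{x+\nu}(f)
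\]
is divisible by $\alpha$ exactly once.

\emph{Step 3: the action of $R_{xy}$.} The linear parts of $W_x\cap W_y$ form the stabilizer of $\mu$ in $\overline{W}_x$. For $a\in R_{xy}$, consider the operator
\[
\hat a=\sum_{w\mu\in\overline{W}_x\mu}w(a)\pr_{w\mu}.
\]
We claim that it preserves $\widetilde{B}$. By reflexivity, it is enough to check this over each discrete valuation ring $R_{(\alpha)}$. Consider the image of $Z_{HC}\otimes R_{(\alpha)}$ in $\prod_\nu R_{(\alpha)}$, where $\nu$ runs over the weights of $V$. By the Chinese remainder theorem, it is a product over the classes of weights for which the $\eta_{x+\nu}$ are congruent modulo $\alpha$. By Step 2, a class meeting $\overline{W}_x\mu$ is either a single weight or a pair $\{\nu,s_\alpha\nu\}\subset\overline{W}_x\mu$. In the second case the corresponding factor is $\{(b,b')\,|\,b\equiv b'\bmod\alpha\}$. Since $s_\alpha(b)\equiv b$ modulo $\alpha$ for all $b\in R$, the operator $\hat a$ lies in the image. This proves the claim.

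The operator $\hat a$ commutes with $\overline{W}_x$, so it preserves $B$. It also commutes with $U$ and $U_x$. Let $B_{yx}$ be the image of the idempotent $\hat 1$. Then $R_{xy}$ acts on $B_{yx}$, extending the action of $R_x$. An element $f\in Z_{HC}$ acts on it as $\eta_y(f)\in R_y$. So $B_{yx}$ is a $U_y$-$U_x$-bimodule.

It is projective on the right as a summand of $B$. The map $u\otimes v\mapsto u_{(1)}v\otimes u_{(2)}$ is an isomorphism $U\otimes V\to V\otimes U$. So $V\otimes(U\otimes_{\varphi_x}R_0)$ is a free left module over $U\otimes_{\varphi_y}R_0$. Its summand $B_{yx}$ is therefore projective on the left. This proves (a).

\emph{Step 4: the line bundle.} The bimodule $R\otimes_{R_{xy}}B_{yx}$ is a bundle, and over $R'$ it equals $\widetilde{B}_\mu$. So it has rank $d^2$, and hence it is $\Hom_R(M_x,M_y)\otimes L_\lambda$ for some $\lambda\in\Lambda$. Its slope is $\bar y-\bar x+\lambda$.

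On the other hand, it is graded. Its fiber at $p_w$ is the summand of $V\otimes\End(\mathsf{Z}(w(t_x\tau)))$ corresponding to the weight $w\mu$ of $V$. The character of this summand is $e^{w\mu}\chi_{\St}^2$. By \eqref{eq:slope}, the slope is $\bar\mu$. So $\lambda=0$, which proves (b).

\emph{Step 5.} Let $V$ be minuscule and $\nu$ a weight of $V$. For $\alpha\in\Phi$, the integers $\langle x,\alpha^\vee\rangle$ and $\langle x+\nu,\alpha^\vee\rangle$ differ by at most $1$. So no hyperplane of the arrangement strictly separates $x$ and $x+\nu$, and they lie in one closed alcove. Hence every $\overline{W}_x$-orbit of weights contains exactly one $\nu$ with $x+\nu\in\overline{C}$. This proves (c).
\end{proof}

\begin{Cor}\label{Cor:transl}
In the situation of Proposition \ref{Prop:transl}, let $N$ be a $U_x$-lattice. Then $T_{yx}N:=B_{yx}\otimes_{U_x}N$ is a $U_y$-lattice, and
\[
\sF_y(T_{yx}N)^{\oplus|W_x\cap W_y|}\simeq\Theta_y\sF_x(N).
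\]
In particular, $\Theta_yM_x\in\add M_y$.
\end{Cor}

\begin{proof}
As an $R_0$-module, $T_{yx}N$ is a summand of a sum of copies of $N$. So it is a lattice. By Proposition \ref{Prop:transl}(b), we have $R\otimes_{R_{xy}}T_{yx}N\simeq\Hom_R(\sF_x(N),M_y)$ on $X^{\reg}$, and hence everywhere by reflexivity. As a $U_y$-module, the left-hand side is a sum of $|W_x\cap W_y|$ copies of $T_{yx}N$. Now apply $\sF_y$. For the last claim take $N=U_x$ and use that $B_{yx}$ is projective over $U_y$.
\end{proof}

\section{Identification of the splitting modules}\label{S:ident}

\begin{Thm}\label{Thm:ident}
For every $x\in\Sigma\cap\overline{C}$ we have $\add M_x=\add\Theta_xE$.
\end{Thm}

\begin{proof}
It is enough to prove that $M_x\in\add E$. Indeed, Lemma \ref{Lem:Theta}(c) then gives $M_x\in\add\Theta_xE$. Moreover, $\Hom_R(E,M_x)$ is then free over $R_0$, hence projective over $U_x$ by Lemma \ref{Lem:CM}. Applying $\sF_x$, we get $\Theta_xE\in\add M_x$.

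\emph{Case 1: $\g$ is not of type $E_8,F_4,G_2$.} For $y\in\Sigma\cap\overline{C}$, let $\CP_y$ be the class of $U_y$-lattices $N$ with $\sF_y(N)\in\add E$. It is closed under direct sums and summands.

\emph{Step 1.} Suppose that $U_{x'}$ and $U_x$ are the same completion of $U$, that is, $\Fr(t_{x'})=\Fr(t_x)$ and $t_{x'}\in Wt_x$. We claim that $\CP_{x'}=\CP_x$.

We have $\varphi_{x'}=\varphi_x$ and $t_{x'}=wt_x$ with $w\in W_H$. By \eqref{eq:equiv}, we get $x'=wx+\beta$ with $\beta\in P^*$. The projection $\bar\beta$ lies in $\Lambda$. Let $\omega\in W_H\ltimes\Lambda$ have linear part $w$ and translation part $\bar\beta$. Composing with an element of $W_{x'}$, we may assume that $\omega C=C$. We have $\tU_{x'}=w_*\tU_x$. The bundle $\omega M_x$ splits this algebra and has slope $\bar x'$, so it is $M_{x'}$. Thus $\sF_{x'}(N)\simeq\omega\sF_x(N)$, and the claim follows from Corollary \ref{Cor:Omega}.

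\emph{Step 2.} Let $V$ be minuscule and $N\in\CP_y$. By Lemma \ref{Lem:small} and Proposition \ref{Prop:transl}(c), the module $V\otimes N$ is a direct sum of modules $T_{y'y}N$. By Corollary \ref{Cor:transl} and Lemma \ref{Lem:Theta}(a), we have $T_{y'y}N\in\CP_{y'}$.

\emph{Step 3.} Put $N=\Hom_R(E,M_x)$. It lies in $\CP_x$ by Lemma \ref{Lem:Theta}(a). By Lemma \ref{Lem:Hopf}(d), the module $U_x\otimes_{R_0}N$ is a direct summand of $\fu\otimes N$. By Lemma \ref{Lem:minuscule} and Step 2, it is a summand of a direct sum of modules from various classes $\CP_{x'}$. Only those $x'$ for which $U_{x'}$ is the same completion as $U_x$ can contribute. By Step 1,
\[
U_x\otimes_{R_0}N\in\CP_x .
\]
So the endomorphism algebra of $\sF_x(U_x\otimes_{R_0}N)$ is free over $R_0$. As an $R_0$-module, this algebra is $\tU_x\otimes_{R_0}\End_{R_0}(N)$. Hence $\End_{R_0}(N)$ is free, and $N$ is free by (AG). Since $N\neq0$, we conclude that $U_x\in\CP_x$, that is, $M_x\in\add E$.

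\emph{Case 2: $\ell$ is sufficiently large.} The alcove $C$ is $\ell$ times a convex polyhedron from a finite list depending only on $\g$. The set $\Sigma$ is a coset of the fixed lattice $P$. It meets each hyperplane of the arrangement in a coset of a lattice of full rank in that hyperplane, because $\langle P,\alpha^\vee\rangle=\BZ$. So there is a constant $c$, depending only on $\g$, such that for large $\ell$:
\begin{itemize}
\item[(i)] every point of $\Sigma\cap\overline{C}$ is within distance $c$ of a point of $\Sigma\cap C$;
\item[(ii)] any two points of $\Sigma\cap C$ are joined by a chain in $\Sigma\cap C$ with steps of length at most $c$;
\item[(iii)] every wall of $C$ contains a point of $\Sigma\cap\overline{C}$ lying on no other wall.
\end{itemize}
By Lemma \ref{Lem:small}, for large $\ell$ Corollary \ref{Cor:transl} applies to all $x,y\in\Sigma\cap\overline{C}$ with $|x-y|\leqslant c$.

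If $y\in C$, it gives $M_x\in\add M_y$, by Lemma \ref{Lem:Theta}(b). By (ii), the class $\mathcal{M}=\add M_y$ is the same for all $y\in\Sigma\cap C$. By (i), it contains $M_x$ for all $x\in\Sigma\cap\overline{C}$. Let $r$ be a wall. Choose $x\in r$ as in (iii), and $y\in\Sigma\cap C$ within distance $c$ of $x$. Then $\Theta_rM_y\simeq\Theta_xM_y\in\add M_x\subset\mathcal{M}$. Since $\End(M_y)=U_y$ is free over $R_0$, Proposition \ref{Prop:rigid} gives $\mathcal{M}=\add E$.
\end{proof}

We can also compute the multiplicities. The algebra $\sA$ is graded by the weights of $T^d$ and of the dilations. A complete set of primitive orthogonal idempotents in its fiber at $0$ can be chosen homogeneous \cite{GG}, and such idempotents lift to $\sA$. So the pairwise non-isomorphic indecomposable summands $E_i$ of $E$ are restrictions of equivariant summands $\CE_i$ of $\CE$.

\begin{Prop}\label{Prop:class}
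Write $M_x\simeq\bigoplus_iE_i^{\oplus m_i}$. Then in $H^*(\CB,\BC)$ we have
\[
\sum_im_i\ch(\CE_i|_\CB)=d\,e^{\bar x},
\]
where $\lambda\in\Lambda$ is identified with $c_1(\CO(\lambda))$.
\end{Prop}

\begin{proof}
The module $\Hom(E,M_x)$ is graded and projective over $\End(E)$. Choosing homogeneous generators, we get a graded isomorphism $M_x\simeq\bigoplus_iE_i\otimes N_i$, where $N_i$ is a graded vector space of dimension $m_i$. By \eqref{eq:char},
\[
\sum_i\ch_w(E_i)\ch(N_i)=e^{wx}\chi_{\St}\qquad\text{for all }w\in W_H .
\]
Here $\ch_w(E_i)$ is the character of the fiber of $\CE_i$ at the fixed point $w\in\CB$. Restriction to the fixed points is injective on equivariant cohomology. So the corresponding identity of equivariant Chern characters holds on $\CB$. It remains to forget the equivariant structure.
\end{proof}

\section{Proofs of the main results}\label{S:proofs}

Let $g,s,e,t,x$ be as in Section \ref{SS:main}. In Section \ref{SS:log} we take $t_0=t$ and $x_0=x$. Then $U_x$ is the completion of $U$ at $(s,Wt)$.

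\subsection{From $s$ to $g$}\label{SS:transport}\

Let $\mathbb{L}$ be an algebraic closure of $\BC((z))$. The curve $s\exp(ze)$ defines a homomorphism $R_0\to\mathbb{L}$, corresponding to the point $(ze,0)$ of $\h\oplus\m$. We extend it to $R$ by sending the maximal ideal of $S$ to zero.

For all but finitely many $a\in\BC$, the element $s\exp(ae)$ lies in $G_0$ and is conjugate to $g$. By (F5), the fibers of $U$ at these points are isomorphic to $U_g$ as $Z_{HC}$-algebras. So the scheme of such isomorphisms dominates the curve, and it has a point over $\mathbb{L}$. Therefore
\begin{equation}\label{eq:transport}
U_x\otimes_{R_0}\mathbb{L}\simeq U_{g,t}\otimes_\BC\mathbb{L}
\end{equation}
as $Z_{HC}$-algebras. Similarly, the dilations give $\End(E)\otimes_{R_0}\mathbb{L}\simeq\sA_e\otimes_\BC\mathbb{L}$.

Extension of scalars from $\BC$ to $\mathbb{L}$ does not change the simple modules of a finite dimensional algebra. Two such algebras that become Morita equivalent over $\mathbb{L}$ are Morita equivalent over $\BC$. This follows from the Nullstellensatz, applied to the scheme of isomorphisms between their basic algebras.

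\subsection{Irreducible modules}\

\begin{proof}[Proof of Theorem \ref{Thm:dim}]
By \eqref{eq:transport}, the simple $U_{g,t}$-modules correspond to the simple modules over $\tU_x\otimes_R\mathbb{L}$. By Theorem \ref{Thm:ident}, we have $\tU_x=\End(\bigoplus_iE_i^{\oplus m_i})$. This is a corner of a matrix algebra over $\End(E)$. So the simple modules in question are the duals of those spaces
\[
\bigoplus_i\Hom(\CE_i,\CL)^{\oplus m_i}
\]
that are nonzero, where $\CL$ runs over the simple exotic sheaves on the Springer fiber of $e$.

Since $\CE_i$ is projective in the exotic heart, $\dim\Hom(\CE_i,\CL)=\chi(\CE_i^\vee\otimes\CL)$. The class of $\CE_i$ in the $K$-theory of the vector bundle $\tilde\h\to\CB$ is the pullback of $\CE_i|_\CB$. By the Riemann-Roch theorem on $\CB$ and Proposition \ref{Prop:class},
\[
\sum_im_i\,\chi(\CE_i^\vee\otimes\CL)=d\cdot D_\CL(\bar x).\qedhere
\]
\end{proof}

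\subsection{Blocks}\

\begin{proof}[Proof of Theorem \ref{Thm:blocks}]
(a) If $x\in C$, then $U_x=\End(M_x)$, and $\add M_x=\add E$ by Theorem \ref{Thm:ident}. So $U_x$ is Morita equivalent to $\End(E)$ over $R_0$. Now apply Section \ref{SS:transport}.

(b) Consider a second set of data, marked with primes. Assume that $[\h,\h]$ and $[\h',\h']$ are identified, together with their Cartan subalgebras, so that $e=e'$ and $\bar x,\bar x'$ lie in the same facet. Each of $R_0,R_0'$ is a power series ring over the completion of $\BC[[\h,\h]]$, the latter denoting the polynomial functions on $[\h,\h]$. After adjoining formal variables to one of them, we can identify $R_0$ with $R_0'$, and then $R$ with $R'$ and $R_x$ with $R'_{x'}$. Adjoining variables does not affect Theorem \ref{Thm:ident}, Lemma \ref{Lem:descent} or \eqref{eq:transport}.

The bundle $\Hom_R(M'_{x'},M_x)$ splits the pullback of $U_x\otimes_{R_x}(U'_{x'})^{\mathrm{op}}$. Its slope $\bar x-\bar x'$ is $\overline{W}_x$-invariant. By Lemma \ref{Lem:descent}, there is a $U_x$-$U'_{x'}$-bimodule $I$ with
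\[
R\otimes_{R_x}I\simeq\Hom_R(M'_{x'},M_x).
\]
Let us tensor with $I$ on the regular locus. This takes $\Hom_R(\CF,M'_{x'})$ to $\Hom_R(\CF,M_x)$, and it intertwines $\sF'_{x'}$ with $\sF_x$. So $\Theta_xE\simeq\Theta'_{x'}E$. By Theorem \ref{Thm:ident}, we get $\add M_x=\add M'_{x'}$.

Thus $R\otimes_{R_x}I$ is a Morita bimodule between $\tU_x$ and $\tU'_{x'}$. Since $R$ is faithfully flat over $R_x$, the bimodule $I$ gives a Morita equivalence between $U_x$ and $U'_{x'}$ over $R_x$. Now apply Section \ref{SS:transport}.
\end{proof}

\subsection{Non-split blocks}\

\begin{proof}[Proof of Theorem \ref{Thm:Brauer}]
Suppose $U_x$ splits over the fraction field of $R_x$. Choose a $U_x$-stable reflexive $R_x$-submodule $M'$ of full rank in the simple module over that field. Then $R\otimes_{R_x}M'$ is a splitting bundle for $\tU_x$. So it is $M_x\otimes L_{-\nu}$ for some $\nu\in\Lambda$, and its slope $\bar x-\nu$ is $\overline{W}_x$-invariant. If a reflection $s_\alpha\in W_H$ fixes $\bar x-\nu$, then $\langle x,(\alpha^*)^\vee\rangle\in\BZ$, and so $s_\alpha\in\overline{W}_x$. Thus $\overline{W}_x$ is the stabilizer of the vector $\bar x-\nu$ in $W_H$. Hence it is parabolic.

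Conversely, let $\overline{W}_x$ be parabolic. Then a base of its root system extends to a base of the root system of $H$. The pairings of $\bar x$ with the corresponding coroots are integers, so we can find $\nu\in\Lambda$ with the same pairings. The slope of $M_x\otimes L_{-\nu}$ is $\overline{W}_x$-invariant. By Lemma \ref{Lem:descent}, this bundle descends to a $U_x$-module of rank $d$ over $R_x$. So $U_x$ splits generically.
\end{proof}

\begin{Rem}\label{Rem:nonsplit}
Let $\g$ be of type $B$, $C$ or $D$, and let $\e^2$ have odd order. Then $t(\alpha)$ has odd order for all $\alpha\in\Phi$. Put $\Phi_t=\{\alpha\in\Delta\,|\,t(\alpha)=1\}$. The torsion of $Q/\BZ\Phi_t$ is a $2$-group, since $2$ is the only bad prime. So every $\alpha\in\Phi$ in the span of $\Phi_t$ lies in $\Phi_t$, and the stabilizer of $t$ is parabolic in $W_H$.

Now let $\g$ be of type $D_4$ and let $\e^2$ have even order. Choose $t$ with $t(\alpha)=\pm1$ for all roots and with $\Phi_t$ of type $4A_1$. Then $s=\Fr(t)$ is central and $H=G$. The stabilizer of $t$ is a proper reflection subgroup of full rank, so it is not parabolic. Thus the completion of $U$ at $(s,Wt)$ does not split. Its blocks over the classes of the elements $s\exp(e)$ are nevertheless described by Theorems \ref{Thm:dim} and \ref{Thm:blocks}.
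\end{Rem}

\begin{thebibliography}{BMR}

\bibitem[AJS]{AJS} H.~H.~Andersen, J.~C.~Jantzen, W.~Soergel, \emph{Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$}, Ast\'erisque 220 (1994).

\bibitem[AG]{AG} M.~Auslander, O.~Goldman, \emph{Maximal orders}, Trans. Amer. Math. Soc. 97 (1960), 1--24.

\bibitem[BK]{BK} E.~Backelin, K.~Kremnizer, \emph{Localization for quantum groups at a root of unity}, J. Amer. Math. Soc. 21 (2008), 1001--1018.

\bibitem[BM]{BM} R.~Bezrukavnikov, I.~Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013), 835--919.

\bibitem[BMR]{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c, D.~Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. 167 (2008), 945--991.

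\bibitem[BR1]{BR1} R.~Bezrukavnikov, S.~Riche, \emph{Affine braid group actions on derived categories of Springer resolutions}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012), 535--599.

\bibitem[BR2]{BR2} R.~Bezrukavnikov, S.~Riche, \emph{Hecke action on the principal block of a semisimple algebraic group}, Compos. Math. 158 (2022), 953--1019.

\bibitem[BG]{BG} K.~Brown, I.~Gordon, \emph{Poisson orders, symplectic reflection algebras and representation theory}, J. Reine Angew. Math. 559 (2003), 193--216.

\bibitem[Ce]{Ce} K.~\v{C}esnavi\v{c}ius, \emph{Purity for the Brauer group}, Duke Math. J. 168 (2019), 1461--1486.

\bibitem[DK]{DK} C.~De Concini, V.~Kac, \emph{Representations of quantum groups at roots of $1$}, Progr. Math. 92 (1990), 471--506.

\bibitem[DKP]{DKP} C.~De Concini, V.~Kac, C.~Procesi, \emph{Quantum coadjoint action}, J. Amer. Math. Soc. 5 (1992), 151--189.

\bibitem[Do]{Do} C.~Dodd, \emph{Equivariant coherent sheaves, Soergel bimodules, and categorification of affine Hecke algebras}, arXiv:1108.4028.

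\bibitem[GG]{GG} R.~Gordon, E.~Green, \emph{Graded Artin algebras}, J. Algebra 76 (1982), 111--137.

\bibitem[IW]{IW} O.~Iyama, M.~Wemyss, \emph{Maximal modifications and Auslander-Reiten duality for non-isolated singularities}, Invent. Math. 197 (2014), 521--586.

\bibitem[Ja]{Ja} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.

\bibitem[Lo]{Lo} I.~Losev, \emph{Quantum category O vs affine Hecke category}, arXiv:2310.03153.

\bibitem[LTV]{LTV} I.~Losev, A.~Tsymbaliuk, T.~Vu, \emph{On De Concini-Kac forms of quantum groups}, arXiv:2601.06696.

\bibitem[Lu]{Lu} G.~Lusztig, \emph{Bases in equivariant $K$-theory. II}, Represent. Theory 3 (1999), 281--353.

\bibitem[So]{So} W.~Soergel, \emph{The combinatorics of Harish-Chandra bimodules}, J. Reine Angew. Math. 429 (1992), 49--74.

\bibitem[Ta]{Ta} T.~Tanisaki, \emph{Quantized flag manifolds and non-restricted modules over quantum groups at roots of unity}, arXiv:2109.03319.

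\bibitem[Vu]{Vu} T.~Vu, \emph{Quantum Harish-Chandra bimodules at roots of unity and affine Hecke category}, arXiv:2606.26331.

\end{thebibliography}

\end{document}
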